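\documentclass[reqno,12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{convention}[equation]{Convention}

\newcommand{\heading}[1]{\par\medskip\noindent\refstepcounter{equation}\textbf{\theequation. #1.}\ }
\newcommand{\topic}[1]{\par\medskip\noindent\textbf{#1.}\ }
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}

\title{Algorithmic solvability of the isotopy problem\\ in codimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
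\maketitle

\begin{abstract}
Let $K$ be a finite simplicial complex of dimension at most $d-3$. We give an algorithm that decides whether two piecewise linear embeddings of $K$ into $\R^d$ are ambient isotopic. Nothing is assumed about the fundamental group or the singularities of $K$, and the dimensions need not lie in the metastable range. For $d\ge5$ the bound on $\dim K$ is best possible, since the problem is known to be undecidable in codimension two.

More generally, we give an algorithm that decides whether a prescribed isomorphism in homology is induced by a map between two finite diagrams of simply connected complexes. Isotopy is reduced to this question by surgery.
\end{abstract}

\section{Introduction}

The aim of this paper is to decide whether two embeddings of a polyhedron into Euclidean space are isotopic, provided that the codimension is at least three. The algorithm is homotopy-theoretic: it solves a lifting problem for diagrams of spaces. We first describe the geometric question, then its translation into homotopy theory, and then the algorithmic result on diagrams.

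\topic{Isotopy of embeddings}
Two piecewise linear (PL) embeddings $f,g\colon K\to\R^d$ of a finite simplicial complex are \emph{isotopic} if there is a PL ambient isotopy $\Phi_t$ of $\R^d$ with $\Phi_0=\id$ and $\Phi_1g=f$. As an input, an embedding is described by a subdivision of $K$ on which it is linear and by the images of the vertices. All coordinates are rational.

\begin{theorem}\label{t:main}
There is an algorithm that, given an integer $d$, a finite simplicial complex $K$ with $\dim K\le d-3$ and PL embeddings $f,g\colon K\to\R^d$, decides whether $f$ and $g$ are isotopic.
\end{theorem}

Algorithms were known in two situations. In the metastable range $2d>3(\dim K+1)$, Weber's theorem \cite{Web} identifies isotopy classes with equivariant homotopy classes of maps from the deleted product of $K$ to $S^{d-1}$. Such classes can be compared by the methods of \v{C}adek, Kr\v{c}\'al and Vok\v{r}\'inek \cite{CKV} and of Filakovsk\'y and Vok\v{r}\'inek \cite{FV}. Outside this range the deleted product invariant is incomplete. Secondly, Nabutovsky and Weinberger \cite{NW99} recognize embeddings of \emph{simply connected manifolds} in codimension at least three up to isotopy. Their result also covers smooth embeddings and other simply connected ambient manifolds, which we do not treat.

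To the best of our knowledge, no algorithm was known outside the metastable range for complexes with singularities, or for manifolds with arbitrary fundamental group. In codimension two there is none: for each $n\ge3$, triviality of knots $S^n\to\R^{n+2}$ is undecidable \cite{NW96}. Hence we obtain a complete answer for $d\ge5$.

\begin{corollary}
Fix $d\ge5$ and $k\ge0$. Isotopy of PL embeddings of complexes of dimension at most $k$ into $\R^d$ is decidable if and only if $k\le d-3$.
\end{corollary}

Theorem~\ref{t:main} concerns two given embeddings. For the different question of whether an embedding exists, see \cite{CKV,FWZ,Sko}. Our algorithm uses exhaustive search in several places, and we prove no bound on its running time.

\topic{Local complements}
Suppose that $K$ is a full subcomplex of a triangulation of $S^d$. For a simplex $\sigma$ of $K$, let $E_\sigma$ be the exterior of the link of $\sigma$ in $K$ inside the link of $\sigma$ in $S^d$. The empty simplex is allowed, and $E_\emptyset$ is the exterior of $K$. These spaces form a diagram $E$, with $E_\tau\subseteq E_\sigma$ whenever $\tau\supseteq\sigma$. In codimension at least three they are all simply connected, whatever the fundamental group of $K$ is. A map between the diagrams of two embeddings has an integer degree; see Section~\ref{s:complements}.

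\begin{theorem}\label{t:criterion}
Let $K$ be non-empty with $\dim K\le d-3$, and let $f$ and $g$ embed $K$ as a full subcomplex in two PL triangulations of $S^d$. The following are equivalent:
\begin{itemize}
\item[(i)] $f$ and $g$ are PL ambient isotopic in $S^d$;
\item[(ii)] there is an orientation preserving homeomorphism $\Phi$ of $S^d$ with $\Phi g=f$;
\item[(iii)] there is a map of diagrams $E^g\to E^f$ of degree one.
\end{itemize}
\end{theorem}

This is a version for polyhedra of the Browder--Casson--Haefliger--Sullivan--Wall theorem on Poincar\'e embeddings \cite[Chapter~11]{Wal}, in the spirit of stratified surgery \cite{Wei}. We prove it directly, including the low-dimensional cases that occur in codimensions three and four.

\topic{Realizing homology isomorphisms}
Condition (iii) is an instance of the following problem. A $P$-complex, for a finite poset $P$, is a diagram of subcomplexes indexed by $P$, as defined in Section~\ref{s:setup}.

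\begin{theorem}\label{t:diagrams}
There is an algorithm that, given a finite poset $P$, finite $P$-complexes $X$ and $Y$ with all $X(a)$ and $Y(a)$ simply connected, and isomorphisms $\varphi_a\colon H_*X(a)\to H_*Y(a)$ for $a\in P$, decides whether there is a map of diagrams $X\to Y$ that induces $\varphi$.
\end{theorem}

\topic{Outline of the proof}
We follow the strategy of \cite{CKV} for lifting problems. One climbs a Moore--Postnikov tower and asks, at each stage, whether some lift to the previous stage lifts further. There are usually infinitely many candidates. In the stable range, \cite{CKV} shows that they form a finitely generated abelian group up to a choice of zero, and that the obstruction is an affine homomorphism. The question then reduces to a computation with generators.

We use the tower of the Hurewicz map of $Y$. Our problem is not stable, but its lifts are still a group up to a choice of zero. Every lift of a homology isomorphism to the $n$-th stage is $(n+1)$-connected, so any two lifts differ by a unique self-equivalence of that stage. These self-equivalences form a polycyclic group. The existence of a further lift becomes an orbit problem for a nilpotent action of this group on a finitely generated abelian group, and an exact sequence gives generators for the next stage.

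For Theorem~\ref{t:criterion}, we start with a homotopy from the identity of $S^d$ to an extension of the given map of diagrams. We cut it along the dual cells of $K$ and turn the pieces into balls by surgery. Coning inside these balls gives a concordance.

\topic{New tools}
Compared with \cite{CKV}, composition of self-equivalences takes the place of the fibrewise H-space structure, and this removes the dimension restriction. The groups involved are close to those in Baues' towers of categories \cite[Chapter~VI]{Bau}, and the nilpotence of their actions comes from \cite{DZ,Hil}. Polycyclic groups were used on Postnikov towers in \cite{FV} to test homotopy of maps. Lifting problems for diagrams were solved in the stable range in \cite{FV2}.

\topic{Plan of the paper}
Section~2 introduces diagrams and the diagram of complements, and Section~3 describes the tower. In Section~4 we prove Theorems~\ref{t:diagrams} and~\ref{t:main}, using results whose proofs are postponed. Section~5 establishes the group structure on lifts, and Section~6 contains the surgery argument. The remaining proofs are collected in Section~7.

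\section{Diagrams over a poset}

\heading{Basic setup}\label{s:setup}
Let $P$ be a finite poset. A \emph{diagram} is a functor from $P$ to spaces. Maps and homotopies are natural, and $[X,Y]$ is the set of homotopy classes. Connectivity and weak equivalence are understood objectwise.

A \emph{$P$-complex} is a CW complex $X$ whose cells carry labels in $P$ such that, for each $a$, the cells with label at most $a$ form a subcomplex $X(a)$. The following facts are proved cell by cell, as for ordinary complexes; see \cite{DZ2}. For a $P$-complex $X$, the functor $[X,-]$ takes weak equivalences to bijections. It takes $n$-connected maps to surjections if $\dim X\le n$. Up to weak equivalence, an $n$-connected map is an inclusion of $P$-complexes with relative cells of dimension greater than $n$.

A \emph{coefficient system} is a functor from $P$ to abelian groups. The cellular chains $C(X)$ of a $P$-complex form a complex of projective coefficient systems, with one generator for each cell. Thus a homology isomorphism between two such complexes is a chain homotopy equivalence. We write $[C,C']$ for the group of chain homotopy classes. For a coefficient system $\pi$, the cohomology $H^n(X;\pi)$ of $\Hom(C(X),\pi)$ equals $[X,K(\pi,n)]$.

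\begin{convention}
A finite $P$-complex is stored as a labelled simplicial complex. Maps and homotopies are stored as PL maps with rational data. Homology, cohomology, the groups $[C(X),C(Y)]$ and induced homomorphisms are computed by integer linear algebra.
\end{convention}

Maps and homotopies of this kind can be enumerated. By simplicial approximation, which preserves subcomplexes, they represent all homotopy classes and detect all homotopies between these representatives. Suppose that a map is \emph{known to exist} subject to finitely many conditions, each of which is decidable or says that two maps are homotopic. Then it can be found by enumeration. We refer to this as \emph{search}.

\heading{The diagram of complements}\label{s:complements}
Let $K$ be a non-empty full subcomplex of a PL triangulation $T$ of the oriented sphere $S^d$, with $\dim K\le d-3$. We count $\emptyset$ as a simplex of $K$ of dimension $-1$, and put $m(\sigma)=d-\dim\sigma\ge3$.

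For $\sigma\ne\emptyset$, the dual cell $D_\sigma$ is the subcomplex of the barycentric subdivision of $T$ spanned by the barycentres of the simplices containing $\sigma$. Let $D_\emptyset$ be the cone on $S^d$. Each $D_\sigma$ is a PL ball of dimension $m(\sigma)$.

\begin{definition}
For $\sigma\in K$, let $E_\sigma\subseteq\partial D_\sigma$ be the subcomplex spanned by the barycentres of those simplices of $T$ that contain $\sigma$ and do not belong to $K$.
\end{definition}

Put $N_\sigma=\bigcup_{\tau\supsetneq\sigma}D_\tau$, where $\tau$ runs over simplices of $K$. This is a derived neighbourhood of the link of $\sigma$ in $K$ inside the sphere $\partial D_\sigma$, and $E_\sigma$ is the closure of its complement. Hence $E_\sigma$ is a compact manifold of dimension $m(\sigma)-1$, and
\[
\partial D_\sigma=N_\sigma\cup E_\sigma,\qquad N_\sigma\cap E_\sigma=\partial E_\sigma=\bigcup_{\tau\supsetneq\sigma}E_\tau .
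\]
By general position, $E_\sigma$ is simply connected.

Let $P$ be the set of simplices of $K$, ordered by reverse inclusion. A simplex of $E_\emptyset$ is a flag $\rho_0\subset\dots\subset\rho_i$ in $T$. We label it by $\rho_0\cap K$, which is a simplex of $K$ by fullness. This makes $E$ a finite $P$-complex with $E(\sigma)=E_\sigma$. Superscripts distinguish the objects belonging to two embeddings $f$ and $g$.

\begin{lemma}\label{l:degree}
There are computable isomorphisms $\varphi_\sigma\colon H_*E^g_\sigma\to H_*E^f_\sigma$ with the following property. Every map $h\colon E^g\to E^f$ extends to a map $\hat h\colon D^g_\emptyset\to D^f_\emptyset$ with $\hat h(D^g_\sigma)\subseteq D^f_\sigma$ for all $\sigma$. If $\varepsilon$ is the degree of $\hat h$ on $S^d$, then $h_*=\varepsilon\varphi_\sigma$ on the reduced homology of every $E^g_\sigma$.
\end{lemma}

We call $\varepsilon$ the \emph{degree} of $h$. Since $E_\sigma$ is a sphere for maximal $\sigma$, the degree is one if and only if $h$ induces $\varphi$. In that case $h$ is a homotopy equivalence on every $E_\sigma^g$.

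\begin{proof}
The pair $(D_\sigma,E_\sigma)$ is a relative CW complex with the cells $D_\tau$, $\tau\supseteq\sigma$. Orient the simplices of $K$, and orient the dual cells using the orientation of $S^d$. The incidence numbers of the dual cells are those of $K$, up to signs depending only on dimensions. So the relative cellular chain complex is the same for $f$ and $g$. The isomorphisms $\widetilde H_i(E_\sigma)\cong H_{i+1}(D_\sigma,E_\sigma)$ now define $\varphi_\sigma$.

Extend $h$ over the cells in order of increasing dimension, by coning. The induced chain map multiplies each generator $D_\tau$ by an integer $\varepsilon_\tau$. It commutes with the boundary, so $\varepsilon_\tau=\varepsilon_{\tau'}$ whenever $\tau$ is a facet of $\tau'$. Hence all $\varepsilon_\tau$ equal $\varepsilon_\emptyset=\varepsilon$.
\end{proof}

\section{Moore--Postnikov tower of the Hurewicz map}

In Sections~3--5, $X$, $Y$ and $\varphi$ are as in Theorem~\ref{t:diagrams}, and $n_0\ge2$ is an upper bound for the dimensions of $X$ and $Y$. We assume that $\varphi$ is the canonical isomorphism on $H_0$, since otherwise the answer is negative.

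Let $B(a)$ be the component of augmentation $1$ in the free simplicial abelian group on $Y(a)$. Then $\pi_iB=H_iY$ for $i\ge1$. By the Dold--Kan correspondence, for a $P$-complex $X'$ the set $[X',B]$ consists of the classes in $[C(X'),C(Y)]$ that preserve the augmentation. Similarly, $\pi_1\Map(X',B)$ is the group of homotopy classes of chain maps $C(X')\to C(Y)$ of degree one. The identity of $C(Y)$ corresponds to the Hurewicz map $Y\to B$.

\begin{definition}
For $2\le n\le n_0$, an \emph{$n$-th stage} consists of an inclusion of $P$-complexes $j_n\colon Y\to Y_n$ and a chain map $r_n\colon C(Y_n)\to C(Y)$ with $r_nj_{n*}=\id$, such that
\begin{enumerate}
\item $j_n$ is $(n+1)$-connected;
\item the homotopy fibres of the map $Y_n\to B$ given by $r_n$ have no homotopy groups above dimension $n$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t:tower}
For $2\le n\le n_0$ there is an $n$-th stage with finite skeleta. Each skeleton, together with the restriction of $r_n$ to it, can be constructed by an algorithm.
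\end{theorem}

The proof is in Section~7. We record three consequences of the definition.

First, the Hurewicz map is $3$-connected, so $Y_2\to B$ is a weak equivalence. Secondly, $j_{n*}$ is injective on homology and surjective up to degree $n+1$. Therefore
\begin{equation}\label{e:riso}
r_n\text{ induces an isomorphism on }H_i\text{ for }i\le n+1.
\end{equation}
Thirdly, $\pi_iY_n\to H_iY$ is injective for $i>n$, so $\pi_iY_n=0$ for $i>n_0$. Homotopy classes of maps into $Y_n$ thus correspond bijectively to their restrictions to the $(n_0+2)$-skeleton of the domain. We store classes of maps between stages as maps between their $(n_0+2)$-skeleta, and we search for homotopies in the $(n_0+3)$-skeleta.

\begin{lemma}[extension]\label{l:ext}
Let $u\colon X'\to X''$ be an $(n+1)$-connected map of simply connected $P$-complexes, and let $s\colon C(X'')\to C(X')$ be a chain map with $su_*\simeq\id$. For every $v\colon X'\to Y_n$ there is exactly one class $w\in[X'',Y_n]$ such that
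\[
wu\simeq v\qquad\text{and}\qquad r_nw_*\simeq r_nv_*s .
\]
\end{lemma}

\begin{proof}
We may assume that $u$ is an inclusion with relative cells of dimension at least $n+2$, and that $Y_n\to B$ is an objectwise fibration. The chain map $r_nv_*s$ gives a map $X''\to B$. After a homotopy, its restriction to $X'$ is the projection of $v$. By condition~2, it lifts cell by cell to an extension of $v$.

Let $w$ and $w'$ be two solutions, deformed so that they agree on $X'$. Choose a homotopy between their projections to $B$. On $X'$ it restricts to a loop in $\Map(X',B)$. The restriction $\pi_1\Map(X'',B)\to\pi_1\Map(X',B)$ is onto, because composition with $s$ is a section. We can therefore change the homotopy to one that is constant on $X'$. This homotopy lifts cell by cell.
\end{proof}

\heading{Consecutive stages}
Let $n\ge3$. The lemma gives a map $p_n\colon Y_n\to Y_{n-1}$ with $p_nj_n=j_{n-1}$ and $r_{n-1}p_{n*}\simeq r_n$. Put
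\[
\Gamma_n=H_{n+1}(Y_{n-1},Y)\cong\ker\bigl(r_{n-1}\colon H_{n+1}Y_{n-1}\to H_{n+1}Y\bigr).
\]
The pair $(Y_{n-1},Y)$ is $n$-connected, so $H^{n+1}(Y_{n-1},Y;\Gamma_n)=\Hom(\Gamma_n,\Gamma_n)$. Let $k_n$ be the image of the identity in
\[
A_n=H^{n+1}(Y_{n-1};\Gamma_n).
\]
This is the Postnikov invariant. The usual construction of a Moore--Postnikov tower (see \cite{Bro} or \cite[Section~7]{CKV}), applied objectwise, shows that the homotopy fibre of $k_n\colon Y_{n-1}\to K(\Gamma_n,n+1)$ is an $n$-th stage. By Lemma~\ref{l:ext} it is equivalent to $Y_n$, so $p_n$ is the principal fibration induced by $k_n$. Consequently, for every $P$-complex $X'$:
\begin{itemize}
\item[(P1)] a class $u\in[X',Y_{n-1}]$ lifts to $Y_n$ if and only if $u^*k_n=0$;
\item[(P2)] the group $H^n(X';\Gamma_n)$ acts on $[X',Y_n]$, naturally in $X'$, and its orbits are the non-empty fibres of $p_{n*}$.
\end{itemize}
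We write the action in (P2) as $v\mapsto v+\alpha$.

\section{Deciding the existence of maps}

\heading{Operations with polycyclic groups}
A \emph{polycyclic sequence} for a group $G$ is a generating sequence $g_1,\dots,g_s$ such that $\langle g_{i+1},\dots,g_s\rangle$ is normal in $\langle g_i,\dots,g_s\rangle$ for each $i$. We need no relations among the $g_i$. An action on an abelian group is \emph{nilpotent} if there is a finite filtration by invariant subgroups with trivial action on the quotients. The following lemma is standard in computational group theory.

\begin{lemma}[orbit and stabilizer]\label{l:orbit}
Let $G$ act nilpotently on a finitely generated abelian group $A$, and let the action of a polycyclic sequence for $G$ be given. For $x,y\in A$, one can decide whether $gx=y$ for some $g\in G$, and find such a $g$ if it exists. One can also compute a polycyclic sequence for the stabilizer of $x$. All elements are output as words in the given sequence.
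\end{lemma}

\begin{proof}
First let $\chi$ be a homomorphism from a group with polycyclic sequence $h_1,\dots,h_s$ to a finitely generated abelian group. Put $H^{(l)}=\langle h_l,\dots,h_s\rangle$. Compute the generator $e_l\ge0$ of the group of integers $e$ with $e\chi(h_l)\in\chi(H^{(l+1)})$. Compute also $w_l\in H^{(l+1)}$ with $\chi(h_l^{e_l}w_l)=0$. Then $h_l^{e_l}w_l$ generates $\ker\chi\cap H^{(l)}$ modulo $\ker\chi\cap H^{(l+1)}$. So these elements form a polycyclic sequence for $\ker\chi$.

Now put $A^0=A$ and $A^{i+1}=\sum_l(g_l-1)A^i$. These are invariant subgroups, and they reach $0$ by nilpotence. Let $H_i=\{g\in G\mid gx-x\in A^i\}$. The formula $\chi_i(g)=gx-x$ defines a homomorphism $H_i\to A^i/A^{i+1}$ with kernel $H_{i+1}$. Starting from $H_0=G$, we compute polycyclic sequences for all $H_i$. The last of them is the stabilizer.

Suppose that $y\equiv x$ modulo $A^i$. If $y\in Gx$, then the class of $y-x$ lies in the image of $\chi_i$. We test this condition. If it holds, we choose a preimage $g$ and replace $y$ by $g^{-1}y$, which is congruent to $x$ modulo $A^{i+1}$. The process ends with a failed test or with $y=x$.
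\end{proof}

\heading{Lifts and self-equivalences}
Let $\mathcal J$ be the ideal of the ring $[C(Y),C(Y)]$ formed by the classes that induce zero in homology. Define
\begin{align*}
L_n&=\{u\in[X,Y_n]\mid r_nu_*\text{ induces }\varphi\},\\
G_n&=\{\gamma\in[Y_n,Y_n]\mid r_n\gamma_*\simeq\psi r_n\text{ for some }\psi\in1+\mathcal J\}.
\end{align*}
The class $\psi=r_n\gamma_*j_{n*}$ is determined by $\gamma$, and membership in both sets is decidable. The next two theorems are proved in Section~5.

\begin{theorem}\label{t:torsor}
The set $G_n$ is a group under composition. If $L_n$ is non-empty, then $G_n$ acts on it freely and transitively.
\end{theorem}

\begin{theorem}\label{t:exact}
Let $3\le n\le n_0$.
\begin{itemize}
\item[(a)] There is a computable nilpotent action of $G_{n-1}$ on $A_n$ and a computable equivariant map $L_{n-1}\to A_n$, $u\mapsto k_u$, such that $u$ lifts to an element of $L_n$ if and only if $k_u=k_n$.
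\item[(b)] There is an exact sequence of groups
\[
H^n(Y;\Gamma_n)\longrightarrow G_n\longrightarrow\{\gamma\in G_{n-1}\mid\gamma\cdot k_n=k_n\}\longrightarrow1 .
\]
Values of the first map and preimages under the second map can be computed.
\end{itemize}
\end{theorem}

\heading{Proof of Theorem~\ref{t:diagrams}}
The map $j_{n_0}$ is $(n_0+1)$-connected and $r_{n_0}j_{n_0*}=\id$. Hence $\varphi$ is induced by a map $X\to Y$ if and only if $L_{n_0}\ne\emptyset$. We carry out two tasks by induction on $n$:
\begin{enumerate}
\item compute a polycyclic sequence for $G_n$;
\item decide whether $L_n$ is non-empty and, if so, compute an element.
\end{enumerate}

Let $n=2$. Since $Y_2\simeq B$, the set $L_2$ is the set of classes in $[C(X),C(Y)]$ that induce $\varphi$, and $\gamma\mapsto\psi$ identifies $G_2$ with $1+\mathcal J$. Whether $L_2$ is non-empty is a system of linear equations over $\Z$.

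The ideal $\mathcal J$ is nilpotent. Indeed, a chain map that is zero in homology is null-homotopic on the bottom term of a complex of projectives. Up to homotopy it thus factors through the quotient by that term, and induction gives $\mathcal J^{n_0+1}=0$. The subgroups $1+\mathcal J^i$ form a central series with quotients $\mathcal J^i/\mathcal J^{i+1}$. List additive generators $x$ of $\mathcal J$, then of $\mathcal J^2$, and so on. The elements $1+x$ form a polycyclic sequence. Maps representing these elements, and an element of $L_2$ if there is one, are found by search.

Let $n\ge3$. If $L_{n-1}$ is empty, so is $L_n$, and we stop. Otherwise we know some $u\in L_{n-1}$, and $L_{n-1}=G_{n-1}u$ by Theorem~\ref{t:torsor}. By Theorem~\ref{t:exact}(a), $L_n$ is non-empty if and only if $k_n$ lies in the orbit of $k_u$. Lemma~\ref{l:orbit} decides this. In the positive case it gives $\gamma$ with $k_{\gamma u}=k_n$, and we find a lift of $\gamma u$ by search. Inverses of generators, needed to evaluate words, are also found by search.

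Lemma~\ref{l:orbit} further gives a polycyclic sequence for the stabilizer of $k_n$. Take preimages of its terms in $G_n$, and append the images of generators of $H^n(Y;\Gamma_n)$. By Theorem~\ref{t:exact}(b), the result is a polycyclic sequence for $G_n$.\qed

\heading{Proof of Theorem~\ref{t:main}}
We may assume that $K$ is non-empty. Choose a cube $Q$ that contains both images in its interior, and form $S^d$ by attaching a cone to $\partial Q$.

The embeddings are isotopic in $\R^d$ if and only if they are isotopic in $S^d$. An isotopy of $\R^d$ gives condition (ii) of Theorem~\ref{t:criterion}, by one-point compactification. Conversely, let $\Phi$ be an orientation preserving PL homeomorphism of $S^d$ with $\Phi g=f$. The complement of $f(K)$ is connected, so by the disc theorem \cite{RS} we can change $\Phi$ to be the identity on the attached cone. Alexander's trick then gives an isotopy supported in $Q$.

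Compute two triangulations of $S^d$ in which $f(K)$ and $g(K)$, respectively, are subcomplexes. They induce two subdivisions of $K$. Replace $K$ by a common subdivision of these, and extend it to both triangulations by coning. Finally, star the simplices outside $K$ in order of decreasing dimension, which makes $K$ full in both.

Now compute $E^f$, $E^g$ and the isomorphisms $\varphi_\sigma$ of Lemma~\ref{l:degree}. By that lemma and Theorem~\ref{t:criterion}, $f$ and $g$ are isotopic if and only if $\varphi$ is induced by a map $E^g\to E^f$. Theorem~\ref{t:diagrams} decides this.\qed

\section{The group structure on lifts}

\heading{Proof of Theorem~\ref{t:torsor}}
The set $G_n$ is a monoid, and it acts on $L_n$ by composition. Let $u,u'\in L_n$, and put $\xi=r_nu_*$ and $\xi'=r_nu'_*$. Both are chain homotopy equivalences. By \eqref{e:riso}, $u$ is an isomorphism on $H_i$ for $i\le n+1$. All spaces are simply connected, so $u$ is $(n+1)$-connected.

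Apply Lemma~\ref{l:ext} with $s=\xi^{-1}r_n$ and $v=u'$. It gives a unique class $\gamma$ with
\[
\gamma u\simeq u'\qquad\text{and}\qquad r_n\gamma_*\simeq\xi'\xi^{-1}r_n .
\]
Since $\xi'\xi^{-1}\in1+\mathcal J$, we have $\gamma\in G_n$. Conversely, any element of $G_n$ that takes $u$ to $u'$ has $\psi\xi\simeq\xi'$, so it equals $\gamma$.

Now take $X=Y$ and $\varphi=\id$. For $\gamma\in G_n$ there is $\gamma'\in G_n$ with $\gamma'\gamma j_n\simeq j_n$, and uniqueness gives $\gamma'\gamma=1$. Hence $G_n$ is a group.\qed

\medskip
In particular, $\gamma\mapsto\gamma j_n$ is a bijection from $G_n$ to the set $L_n$ formed for $X=Y$ and $\varphi=\id$. Its inverse is computable by search.

\heading{Proof of Theorem~\ref{t:exact}(a)}
Write $Z=Y_{n-1}$, $r=r_{n-1}$, $\Gamma=\Gamma_n$ and $G=G_{n-1}$. Since $r\gamma_*\simeq\psi r$, each $\gamma\in G$ preserves the subsystem $\Gamma\subseteq H_{n+1}Z$. We let $G$ act on $A_n=H^{n+1}(Z;\Gamma)$ by
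\[
\gamma\cdot x=\gamma_*(\gamma^{-1})^*x,
\]
where $\gamma_*$ acts on the coefficients.

We have $C(Z)\cong C(Y)\oplus\ker r$. The second summand is a complex of projectives with no homology below degree $n+1$, and with homology $\Gamma$ in that degree. This gives an exact sequence
\[
0\longrightarrow H^{n+1}(Y;\Gamma)\xrightarrow{\ r^*\ }A_n\xrightarrow{\ e\ }\Hom(\Gamma,\Gamma)\longrightarrow0,
\]
in which $e$ evaluates a class on $\Gamma\subseteq H_{n+1}Z$. By definition, $e(k_n)=\id$.

For $u\in L_{n-1}$ the composite $u^*r^*$ is an isomorphism. So there is exactly one class $k_u\in A_n$ with
\[
e(k_u)=\id\qquad\text{and}\qquad u^*k_u=0,
\]
and it is computable by linear algebra. The class $\gamma\cdot k_u$ satisfies these two conditions for $\gamma u$, whence $k_{\gamma u}=\gamma\cdot k_u$. By (P1), $u$ lifts if and only if $k_u=k_n$. Any lift lies in $L_n$, because $rp_{n*}\simeq r_n$.

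It remains to prove nilpotence. We use the following theorem \cite{DZ,Hil}: if a group acts on a simply connected space by homotopy classes of self-equivalences, then, for each $l$, it acts nilpotently on $\pi_i$ for all $i\le l$ if and only if it acts nilpotently on $H_i$ for all $i\le l$.

By \eqref{e:riso}, $G$ acts trivially on $H_iZ(a)$ for $i\le n$, hence nilpotently on $\pi_iZ(a)$ for $i\le n$. For $i>n$, the group $\pi_iZ(a)$ embeds equivariantly in $H_iY(a)$, where the action is trivial. Therefore $G$ acts nilpotently on every $H_iZ(a)$.

Multiplying by the powers of the augmentation ideal of $\Z G$, we obtain finite filtrations of the coefficient systems $H_qZ$ and $\Gamma$ with trivial action on the quotients. So $G$ acts nilpotently on $\operatorname{Ext}^p(H_qZ,\Gamma)$. The universal coefficient spectral sequence shows that $A_n$ has a finite invariant filtration whose quotients are subquotients of these groups. Thus the action on $A_n$ is nilpotent.\qed

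\heading{Proof of Theorem~\ref{t:exact}(b)}
For $\gamma\in G_n$, let $\bar\gamma\in G_{n-1}$ be the element with $\bar\gamma j_{n-1}\simeq p_n\gamma j_n$. The maps $\bar\gamma p_n$ and $p_n\gamma$ are homotopic on $Y$, and both have composite $\psi r_n$ with $r_{n-1}$. They are homotopic by Lemma~\ref{l:ext}. It follows that $\gamma\mapsto\bar\gamma$ is a homomorphism.

An element $\delta\in G_{n-1}$ lies in its image if and only if $\delta j_{n-1}$ lifts to $Y_n$. Apply part (a) to $X=Y$, where $k_{j_{n-1}}=k_n$. It shows that this happens if and only if $\delta\cdot k_n=k_n$. A preimage of $\delta$ is then found by search.

For $\alpha\in H^n(Y;\Gamma_n)$, put $\gamma_\alpha=\id+r_n^*\alpha\in[Y_n,Y_n]$. Since $p_n\gamma_\alpha\simeq p_n$, this is an element of $G_n$ with $\psi=1$. By naturality of the action, $\gamma_\alpha j_n=j_n+\alpha$. So, by (P2), the elements $\gamma_\alpha$ exhaust the kernel of $\gamma\mapsto\bar\gamma$. For $v=j_n+\beta$ we have $r_nv_*\simeq\id$, and therefore
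\[
\gamma_\alpha\gamma_\beta j_n=\gamma_\alpha v=v+v^*r_n^*\alpha=j_n+\beta+\alpha .
\]
Hence $\gamma_\alpha\gamma_\beta=\gamma_{\alpha+\beta}$, and the sequence is exact.

To compute $\gamma_\alpha$, it suffices to compute $j_n+\alpha$. Let $Z^+$ be the mapping cylinder of $p_n$. Since $(Y_n,Y)$ is $(n+1)$-connected, we have
\[
H^{n+1}(Z^+,Y_n;\Gamma_n)\cong H^{n+1}(Y_{n-1},Y;\Gamma_n)=\Hom(\Gamma_n,\Gamma_n).
\]
Let $\kappa$ correspond to the identity. Consider a map $w\colon(Y\times I,Y\times\partial I)\to(Z^+,Y_n)$ that starts at $j_n$. Then $w^*\kappa\in H^n(Y;\Gamma_n)$ is the difference class of the two lifts for the principal fibration $p_n$. With a suitable sign convention, $w$ therefore ends at $j_n+w^*\kappa$, and every class occurs as some $w^*\kappa$. The condition $w^*\kappa=\alpha$ is decidable, so such a $w$ is found by search.\qed

\section{From maps of diagrams to isotopies}

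In this section we prove the implication (iii)$\Rightarrow$(i) of Theorem~\ref{t:criterion}. We fix a map $h\colon E^g\to E^f$ of degree one and its extension $\hat h$ from Lemma~\ref{l:degree}. The symbols $D_\sigma$, $E_\sigma$, $N_\sigma$ without superscript refer to $f$. Manifolds are compact and PL. A \emph{framing} is a trivialization of the stable tangent bundle.

Besides the basic PL topology of \cite{RS}, including the $h$-cobordism theorem, we use two results.

\begin{theorem}[$\pi$--$\pi$ theorem; {\cite[Theorem~3.3]{Wal}}]\label{t:pipi}
Let $(V;R,W)\to(V';R',W')$ be a degree one normal map of manifold triads of dimension at least six. Assume that $V'$ and $W'$ are connected and simply connected, and that $(R,\partial R)\to(R',\partial R')$ is a simple homotopy equivalence. Then the map is normally bordant, relative to $R$, to a homotopy equivalence of triads.
\end{theorem}

\begin{theorem}[concordance implies isotopy; \cite{Lic}, see also \cite{Hud}]\label{t:conc}
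Let $\dim K\le d-3$, and let $\Theta\colon K\times I\to S^d\times I$ be a PL embedding with $\Theta^{-1}(S^d\times i)=K\times i$ for $i=0,1$. Then its two ends are PL ambient isotopic embeddings of $K$ into $S^d$.
\end{theorem}

\heading{Dissections}
Let $cK$ be the cone on $K$ with vertex $c$. A \emph{dissection} of a manifold $M$ is a covering by submanifolds $M_\rho$, the \emph{pieces}, indexed by the non-empty simplices $\rho$ of $cK$. We require that $M_\rho\cap M_{\rho'}=M_{\rho\cup\rho'}$, which is to be empty if $\rho\cup\rho'$ is not a simplex. We also require that, away from the smaller pieces, $M_\rho$ has a product neighbourhood $M_\rho\times\rho$ in which the pieces are the products of $M_\rho$ with the dual cells of the simplex $\rho$.

The preimages of the dual cells under a simplicial map $M\to cK$ form a dissection. So do the preimages of the pieces under a map transverse to a dissection; see \cite{Coh,BRS}. Each piece has a trivialized normal bundle, so a framing of $M$ induces framings of all pieces.

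The simplicial map $T\to cK$ that is the identity on $K$ and sends all other vertices to $c$ gives a dissection of $S^d$. Its piece with index $\sigma\neq\emptyset$ is $D_\sigma$, and its piece with index $c\sigma$ is $E_\sigma$.

\begin{definition}
A \emph{bridge} consists of
\begin{enumerate}
\item a framed $(d+2)$-manifold $V_\emptyset$ with $\partial V_\emptyset=D^f_\emptyset\cup M\cup D^g_\emptyset$, where the two balls are disjoint and meet $M$ in $\partial M=\partial D^f_\emptyset\sqcup\partial D^g_\emptyset$;
\item a dissection of $M$ extending those of the two boundary spheres, whose pieces with indices $\sigma\ne\emptyset$ and $c\sigma$ are denoted by $V_\sigma$ and $W_\sigma$;
\item a map $F\colon V_\emptyset\to D_\emptyset$ that equals $\id$ on $D^f_\emptyset$ and $\hat h$ on $D^g_\emptyset$, and satisfies $F(V_\sigma)\subseteq D_\sigma$ and $F(W_\sigma)\subseteq E_\sigma$ for all $\sigma$.
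\end{enumerate}
\end{definition}

\begin{lemma}\label{l:bridge}
After a homotopy of $h$ and $\hat h$, a bridge exists.
\end{lemma}

\begin{proof}
Use collars of the pieces, in order of increasing dimension, to deform $\hat h$ through maps that preserve the pieces. We can arrange that it is a product in the normal directions, and that the preimage of each piece is the corresponding piece. Since $\hat h$ has degree one on $S^d$, there is a homotopy $F\colon M=S^d\times I\to S^d$ from $\id$ to $\hat h$. Make it transverse to the dissection relative to the ends, and pull the dissection back. Take $V_\emptyset=D^{d+1}\times I$ and extend $F$ arbitrarily.
\end{proof}

\heading{Fillings}
For a bridge and $\sigma\in K$, the manifold $V_\sigma$ has dimension $m(\sigma)+1$, and its boundary is $R_\sigma\cup W_\sigma$, where
\[
R_\sigma=D^f_\sigma\cup D^g_\sigma\cup\bigcup_{\tau\supsetneq\sigma}V_\tau,\qquad
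\partial R_\sigma=\partial W_\sigma=E^f_\sigma\cup E^g_\sigma\cup\bigcup_{\tau\supsetneq\sigma}W_\tau .
\]
A \emph{filling} of $\sigma$ is a framed manifold $V$ with $\partial V=R_\sigma\cup W$, together with a map $(V,W)\to(D_\sigma,E_\sigma)$. On $R_\sigma$, the framing and the map must be those of the bridge. Two fillings are \emph{bordant} if they are framed bordant over $(D_\sigma,E_\sigma)$, relative to $R_\sigma$. A filling is \emph{standard} if $V$ is a PL ball and $W\to E_\sigma$ is a homotopy equivalence. The bridge has its own filling $(V_\sigma,W_\sigma)$ of each $\sigma$.

\begin{lemma}\label{l:replace}
The filling of $\sigma$ in a bridge can be replaced by any bordant filling, without changing the fillings of the simplices not contained in $\sigma$.
\end{lemma}

\begin{proof}
This is the usual extension of a bordism. For $\sigma=\emptyset$ we simply substitute the new filling. Let $\sigma\ne\emptyset$.

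First consider a framed bordism $U$ from one piece $M_\rho$ to a manifold $M'_\rho$, relative to the boundary, with a map to the corresponding piece of $S^d$. Remove a boundary collar from $M_\rho$, and deform $F$ so that on the product neighbourhood $M_\rho\times\rho$ it factors through $M_\rho$. Attach $U\times\rho$ to $V_\emptyset$ along this neighbourhood. The effect on $M$ is to replace $M_\rho\times\rho$ by
\[
(U\times\partial\rho)\cup(M'_\rho\times\rho).
\]
We dissect the new part by the dual cells of $\partial\rho$ and of $\rho$. The framing and the map extend as products, so we obtain a new bridge. Only pieces indexed by faces of $\rho$ have changed.

Now let $(\mathcal V,\mathcal W)$ be a bordism from $(V_\sigma,W_\sigma)$ to a filling $(V,W)$. Apply the construction with $\rho=c\sigma$ and $U=\mathcal W$. This replaces $W_\sigma$ by $W$ and $V_\sigma$ by $V_\sigma\cup\mathcal W$. The manifold $\mathcal V$ is a bordism from $V_\sigma\cup\mathcal W$ to $V$, relative to the boundary. Apply the construction again, with $\rho=\sigma$ and $U=\mathcal V$.
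\end{proof}

\begin{proposition}\label{p:standard}
Suppose that the fillings of all $\tau\supsetneq\sigma$ in a bridge are standard. Then the filling of $\sigma$ is bordant to a standard one.
\end{proposition}

\begin{proof}
Here we treat the case $m(\sigma)\ge5$. The cases $m(\sigma)=3,4$ are done in Section~7. Choose a function $t\colon V_\sigma\to I$ that equals $0$ on $D^f_\sigma$ and $1$ on $D^g_\sigma$, and consider
\[
(F,t)\colon(V_\sigma;R_\sigma,W_\sigma)\longrightarrow(D_\sigma\times I;R',E_\sigma\times I),\qquad R'=(D_\sigma\times\partial I)\cup(N_\sigma\times I).
\]
The framing makes this a normal map.

The manifolds $R_\sigma$ and $R'$ are covered by corresponding balls, whose intersections are again corresponding balls or empty. Their boundaries are covered in the same way by simply connected pieces. On each of these the map is a homotopy equivalence, by the hypothesis and because $h$ is an objectwise equivalence. By the gluing theorem and the sum formula for Whitehead torsion, $(R_\sigma,\partial R_\sigma)\to(R',\partial R')$ is a simple homotopy equivalence. The map is the identity on $D^f_\sigma$, so it has degree one.

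Both $D_\sigma$ and $E_\sigma$ are simply connected. Theorem~\ref{t:pipi} gives a bordant filling $(V,W)$ that is a homotopy equivalence of triads. Then $V$ is contractible, has simply connected boundary and has dimension at least six. Hence it is a PL ball.
\end{proof}

\heading{Proof of Theorem~\ref{t:criterion}, (iii)$\Rightarrow$(i)}
Start with the bridge of Lemma~\ref{l:bridge}. Apply Proposition~\ref{p:standard} and Lemma~\ref{l:replace} to the simplices in order of decreasing dimension, ending with $\emptyset$. We obtain a bridge in which every $V_\sigma$ is a PL ball.

For $\sigma\ne\emptyset$, let $K_\sigma$ be the dual cone of $\sigma$ in $K$, with base $\partial K_\sigma=\bigcup_{\tau\supsetneq\sigma}K_\tau$. The prism $K_\sigma\times I$ is a PL cone on
\[
(K_\sigma\times\partial I)\cup(\partial K_\sigma\times I).
\]
We embed the prisms into the balls $V_\sigma$ by downward induction on $\dim\sigma$. The base of the cone is already embedded in $R_\sigma\subseteq\partial V_\sigma$, by $f$, by $g$ and by the previous steps. Since $V_\sigma$ is a cone on its boundary, we extend conically. The interiors of the balls $V_\sigma$ are disjoint from each other and from $\partial M$. We thus obtain a PL embedding $K\times I\to M$ that meets $\partial M$ precisely in its ends, which are $f$ and $g$.

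The manifold $M$ is the complement of the interiors of two disjoint balls in the PL sphere $\partial V_\emptyset$. So there is a PL homeomorphism $M\cong S^d\times I$ that is the identity at the end belonging to $f$. At the other end it is some homeomorphism $\Psi$ of $S^d$. The map $F\colon M\to S^d$ has degree one on both ends, so $\Psi$ preserves the orientation and is PL isotopic to the identity. By Theorem~\ref{t:conc}, $f$ is isotopic to $\Psi g$, and hence to $g$.\qed

\section{Remaining proofs}

\medskip\noindent\textbf{Theorem~\ref{t:tower} (restatement).} \emph{For $2\le n\le n_0$ there is an $n$-th stage with finite skeleta. Each skeleton, together with the restriction of $r_n$ to it, can be constructed by an algorithm.}

\begin{proof}
By \cite{FFWZ}, for a finite simply connected simplicial complex and $i\ge2$, one can compute simplicial maps from triangulated $i$-spheres that represent generators of $\pi_i$. (The certificate of simple connectivity used there can be found by search.)

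Start with $Z=Y$ and $r=\id$. For $i=n+1,n+2,\dots$ and each $a\in P$, proceed as follows. Compute generators of $\pi_iZ(a)$ and their images in $H_iY(a)$ under the Hurewicz homomorphism followed by $r$. Linear algebra gives generators of the kernel of $\pi_iZ(a)\to H_iY(a)$. Attach $(i+1)$-cells with label $a$ along them, as simplicial mapping cones. The chain map $r$ extends over these cells, because it sends the attaching cycles to boundaries. Then attach $(i+1)$-spheres with label $a$, and let $r$ send them to cycles that generate $H_{i+1}Y(a)$.

After step $i$, the map $\pi_iZ\to\pi_iB$ is injective and $\pi_{i+1}Z\to\pi_{i+1}B$ is surjective. Later steps preserve both properties. In the union $Y_n$, all new cells have dimension at least $n+2$, which gives condition~1. The map $\pi_iY_n\to\pi_iB$ is injective for $i=n+1$ and bijective for $i>n+1$, which gives condition~2.
\end{proof}

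\medskip\noindent\textbf{Proposition~\ref{p:standard} (restatement, low dimensions).} \emph{Let $m=m(\sigma)\in\{3,4\}$, and suppose that the fillings of all $\tau\supsetneq\sigma$ are standard. Then the filling of $\sigma$ is bordant to a standard one.}

\begin{proof}
Write $E=E_\sigma$ and $R=R_\sigma$. If $\sigma$ is maximal, which is always so for $m=3$, then $E=S^{m-1}$. Otherwise $m=4$, and $\sigma$ is properly contained in $q+1\ge1$ simplices, all of them maximal. Then $E$ is a $3$-sphere with $q+1$ open balls removed, so it is homotopy equivalent to a wedge of $q$ two-spheres. In every case the stabilization $\pi_m(E)\to\pi_m^s(E)$ is onto, because $\eta$ and $\eta^2$ generate the first two stable stems.

\emph{It suffices to find one standard filling.} Two fillings, glued along $R$, define an element of the framed bordism group
\[
\Omega^{\mathrm{fr}}_{m+1}(D_\sigma,E)\cong\pi_m^s(E),
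\]
which vanishes if and only if they are bordant. Given a standard filling $(V,W)$ and $\alpha\in\pi_m(E)$, change the map $W\to E$ by $\alpha$ in a small interior disc. Extend it over $V$, using that $D_\sigma$ is contractible. This changes the bordism class by the stabilization of $\alpha$. The map on homology is unchanged, since $H_m(W)=0$, so the filling remains standard. Hence, if one standard filling exists, every bordism class contains one.

\emph{The case of a maximal simplex.} Here $R$ consists of two disjoint $m$-balls. Identify them with the ends of $V=D^m\times I$, choosing the orientations so that the framing extends over $V$. Put $W=S^{m-1}\times I$. The maps from the two ends of $W$ to $E$ have the same degree $\pm1$, since $W_\sigma$ is an oriented bordism between them. They extend to a homotopy equivalence $W\to E$, which extends to a map $V\to D_\sigma$.

\emph{The case of a non-maximal simplex.} Now $R$ is the union of the $4$-balls $D^f_\sigma$ and $D^g_\sigma$ with $q+1$ one-handles $V_\tau$. Being orientable, it is a boundary connected sum of $q$ copies of $S^1\times D^3$. Embed it in the standard way in the boundary of $V=D^5$. The closure $W$ of its complement in $\partial V$ is a boundary connected sum of $q$ copies of $S^2\times D^2$.

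Framings of $R$ are classified by an orientation and an element of $H^1(R;\Z/2)$. A reflection changes the former. Twists of the one-handles by the generator of $\pi_1SO(3)$ change the latter arbitrarily. We can therefore choose the embedding so that the given framing of $R$ extends over $V$.

It remains to extend $F\colon\partial R=\partial W\to E$ over $W$. Let $x_1,\dots,x_q\in\pi_2(E)$ be the images of the spheres $S^2\times\mathrm{pt}$. They generate $\pi_2(E)=H_2(E)$, because these spheres generate $H_2(\partial R)$, and $\partial R$ contains $E^f_\sigma$, on which $F$ is the identity.

Relative to its boundary, $W$ has $q$ two-handles and one four-handle. Since $E$ is simply connected, $F$ extends over the two-handles. Let $o\in\pi_3(E)$ be the obstruction on the four-handle. The complement of that handle is a framed bordism from $F|_{\partial R}$ to $o\colon S^3\to E$, where $S^3$ has the bounding framing. But $F|_{\partial R}$ also bounds the framed map $W_\sigma\to E$. Therefore $o$ is stably trivial.

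The group $\pi_3(E)$ is freely generated by the Hopf maps of the $q$ spheres and the Whitehead products of distinct spheres. The Whitehead square of $S^2$ is twice the Hopf map, up to sign. So the stably trivial elements are exactly the sums of Whitehead products, and they all have the form $\sum_i[x_i,y_i]$ with $y_i\in\pi_2(E)$.

Change the extension on the $i$-th two-handle by $y_i$. The difference of the two obstructions is the obstruction to extending a map over the top cell of the double of $W$. This double is a connected sum of $q$ copies of $S^2\times S^2$, and the two factors of the $i$-th copy are mapped by $x_i$ and $y_i$. The difference is thus $\pm\sum_i[x_i,y_i]$, and we can arrange that $o=0$.

The resulting map $W\to E$ is onto on $H_2$. Both spaces are homotopy equivalent to wedges of $q$ two-spheres, so it is a homotopy equivalence. Any extension $V\to D_\sigma$ completes a standard filling.
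\end{proof}

\heading{Proof of Theorem~\ref{t:criterion}, (i)$\Rightarrow$(ii)$\Rightarrow$(iii)}
The first implication is clear. For the second, we describe $E$ without reference to the triangulation of $S^d$, using homotopy links as in \cite{Qui}.

Fix one embedding. For $\sigma\ne\emptyset$, let $U_\sigma$ be the open star of $\sigma$ in $K$. Let $\Lambda_\sigma$ be the space of paths $\omega\colon I\to S^d$ with $\omega(0)\in U_\sigma$ and $\omega(t)\notin K$ for $t>0$. Put $\Lambda_\emptyset=S^d\smallsetminus K$. Inclusions and evaluation at $1$ make $\Lambda$ a diagram over $P$.

For $x\in E_\sigma$ with $\sigma\ne\emptyset$, let $\bar x\in U_\sigma$ be obtained by deleting the barycentric coordinates of $x$ at the vertices outside $K$ and normalizing. Send $x$ to the segment from $\bar x$ to $x$. Together with the inclusion $E_\emptyset\subseteq\Lambda_\emptyset$, this defines a map of diagrams $E\to\Lambda$. We claim that it is a weak equivalence.

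Let $O_\sigma$ be the open star of $\sigma$ in $T$, with $O_\emptyset=S^d$. The set $O_\sigma\smallsetminus K$ is the union of the open simplices that contain $\sigma$ and are not in $K$, so it deformation retracts onto $E_\sigma$. This settles the case $\sigma=\emptyset$.

For $\sigma\ne\emptyset$, let $\Lambda'_\sigma\subseteq\Lambda_\sigma$ consist of the paths that stay in $O_\sigma$. This inclusion is a weak equivalence, as a compact family of paths can be shortened into $O_\sigma$. Place the origin at the barycentre of $\sigma$. Multiplication by numbers in $(0,1]$ preserves both $U_\sigma$ and $O_\sigma\smallsetminus K$. The two homotopies
\[
t\mapsto(1-s+st)\,\omega(t)\qquad\text{and}\qquad t\mapsto t\,\omega(t-st+s),\qquad s\in I,
\]
performed one after the other, deform $\Lambda'_\sigma$ onto the space of segments from the origin to points of $O_\sigma\smallsetminus K$. Hence evaluation $\Lambda'_\sigma\to O_\sigma\smallsetminus K$ is a homotopy equivalence. The map from $E_\sigma$ lands in $\Lambda'_\sigma$, and its composite with the evaluation is the inclusion. This proves the claim.

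A homeomorphism $\Phi$ as in (ii) induces an isomorphism $\Lambda^g\cong\Lambda^f$. Since $E^g$ is a $P$-complex, the weak equivalences
\[
E^g\longrightarrow\Lambda^g\cong\Lambda^f\longleftarrow E^f
\]
determine a map $h\colon E^g\to E^f$. For a maximal simplex $\tau$, the sphere $E_\tau$ represents the generator of $H_{m(\tau)-1}(\Lambda_\tau)$ that is singled out, through local Alexander duality, by the orientations of $\tau$ and of $S^d$. The homeomorphism $\Phi$ preserves both orientations. Therefore $h$ has degree one on $E^g_\tau$, and by Lemma~\ref{l:degree} it has degree one.\qed

\end{document}
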